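# A short proof of the smoothed shadow bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof of the Dadush–Huiberts bounds on the smoothed shadow size and on the smoothed complexity of the simplex method. The idea is to measure the edges of the polar polygon in barycentric coordinates. A dilation shows that the edges are long on average, and integration by parts bounds their total length. The argument also gives a stronger result: for small Gaussian noise, the expected shadow size in a fixed plane is $O(d^{3/2}\sigma^{-3/2}\log^{3/4}n)$.

## 1. Known and new results

Throughout, $n\ge d\ge3$, the matrix $A$ has independent random rows $a_1,\dots,a_n\in\mathbb R^d$ with means $\bar a_i$, and $W\subset\mathbb R^d$ is a fixed two-dimensional subspace. Put $Q=\operatorname{conv}(a_1,\dots,a_n)$. The number of edges of $Q\cap W$ bounds the length of shadow vertex paths on $\{x:Ax\le\mathbf 1\}$ with objectives in $W$. In the *Gaussian model*, $a_i\sim\mathcal N(\bar a_i,\sigma^2\mathrm{Id})$ and $\|\bar a_i\|\le1$.

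### Previous work

Spielman and Teng [ST] proved the first polynomial bound on the expected number of edges. After improvements by Deshpande and Spielman [DS] and Vershynin [V], Dadush and Huiberts [DH] proved the bound

$$O\big(d^2\sigma^{-2}\sqrt{\log n}+d^{5/2}\sigma^{-1}\log n+d^{5/2}\log^{3/2}n\big).\tag{1}$$

They derived it from a theorem on log-Lipschitz noise. They also gave a two-phase simplex method that solves smoothed linear programs with an expected number of pivots

$$O\big(d^2\sigma^{-2}\sqrt{\log n}+d^3\log^{3/2}n\big).\tag{2}$$

Huiberts, Lee and Zhang [HLZ] extended this machinery to obtain the shadow bound $O(d^{13/4}\sigma^{-3/2}\log^{5/4}n)$ for $\sigma\le1/(8d\sqrt{\log n})$. Bach and Huiberts [BH] obtained $O(d^{11/4}\sigma^{-1/2}\log^{7/4}n+d^3\log^2n)$ pivots by making the plane random. Their result does not cover a fixed plane. For very small $\sigma$, their pivot bound remains better than ours.

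### Results

For a $d$-element set $I\subseteq[n]$, let $F_I=\operatorname{conv}(a_i:i\in I)$. Call $I$ *active* if $F_I$ is a face of $Q$ that meets $W$, and let $N$ be the number of active sets. Almost surely $Q\cap W$ has at most $N$ edges (see Section 2).

**Theorem 1.** *In the Gaussian model, for every $\sigma>0$,*
$$\mathbb E N=O\Big(d^{3/2}\log^{3/4}n\,\big(\sigma^{-1}+\sqrt{d\log n}\big)\big(\sigma^{-1}+\sqrt{\log n}\big)^{1/2}\Big).$$

Up to constants, (1) equals $d^2\sqrt{\log n}\,(\sigma^{-1}+\sqrt{d\log n})(\sigma^{-1}+\sqrt{\log n})$. So Theorem 1 improves (1) by a factor of at least $\sqrt d$ for all parameters. It improves the bound of [HLZ] by a factor $d^{7/4}\sqrt{\log n}$.

The same proof gives the general theorem of [DH], under their hypotheses.

**Theorem 2.** *Suppose that each $a_i$ has $\|\bar a_i\|\le1$ and a density $\mu_i$ such that:*

- *$\log\mu_i$ is $L$-Lipschitz;*
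- *the normalized restriction of $\mu_i$ to any line has variance at least $\tau^2$;*
- *$\Pr[\|a_i-\bar a_i\|\ge R]\le 1/\big(d\binom nd\big)$;*
- *$\int_r^\infty\Pr[|\langle a_i-\bar a_i,u\rangle|\ge s]\,ds\le r/n$ for every unit vector $u$.*

*Then $\mathbb EN=O\big(d^{3/2}L(1+R)(1+r)/\tau\big)$.*

A *smoothed LP* is $\max\{c^\top x:Ax\le b\}$, where $c\ne0$ is fixed and the rows of $(A,b)$ are independent Gaussians with covariance $\sigma^2\mathrm{Id}$ and means of norm at most $1$. As in [DH], to *solve* it is to find an optimum, establish infeasibility, or find an *improving ray*, meaning a vector $x$ with $Ax\le0$ and $c^\top x>0$.

**Theorem 3.** *A two-phase shadow vertex simplex method solves a smoothed LP with an expected number of pivots*
$$O\big(d^{3/2}\sigma^{-3/2}\log^{3/4}n+d^3\log^{3/2}n\big).$$

This implies (2), since $\sigma^{-3/2}\log^{3/4}n\le\sigma^{-2}\sqrt{\log n}+\log^{3/2}n$.

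### What is simpler, and what is borrowed

The proof in [DH] bounds the length of an edge conditioned on its appearance. It uses Blaschke's change of variables, conditions on a hyperplane and a projected shape, and analyzes the chords of the resulting random simplex. Gaussian noise requires a detour through an auxiliary Laplace–Gaussian distribution. The algorithm uses dependent constraints and a degenerate starting vertex, so the shadow bound must be re-examined for it.

None of these steps is needed here. Lemmas 4 and 5 replace the geometric analysis and apply to Gaussians directly. The resulting bound is strong enough that Vershynin's algorithm, with crude parameters, can use it as a black box.

Counting edges through their lengths is due to Kelner and Spielman [KS]. The vector $v$ and point $p$ used below come from the analysis of longest chords in [DH]. Comparing outcomes with nearby outcomes that have slack is a standard device in this area [ST, KS]. The Gaussian estimate for the trace of a Hessian is familiar from online learning [ALST]. Our Cauchy–Schwarz step plays the role of the length-versus-angle tradeoff in [HLZ].

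Besides the textbook description of the shadow vertex rule, we use three standard facts about a standard Gaussian vector $g\in\mathbb R^k$:

- *Concentration:* $\Pr[\varphi(g)>\mathbb E\varphi(g)+Kt]\le e^{-t^2/2}$ if $\varphi$ is $K$-Lipschitz and $t\ge0$.
- *Maximum:* $\mathbb E\|g\|_\infty\le\sqrt{2\log 2k}$.
- *Integration by parts:* $\mathbb E\operatorname{tr}\nabla^2\varphi(g)=\mathbb E\langle\nabla\varphi(g),g\rangle$ if $\varphi$ is smooth with bounded first and second derivatives.

## 2. Two lemmas

Assume that the $a_i$ have densities. If $n=d$, then $Q=F_{[d]}$ and there is at most one active set and one edge, so we take $n>d$. Let $z_i$ be the projection of $a_i$ onto $W^\perp\cong\mathbb R^{d-2}$, and define

$$\Lambda=\Big\{\lambda\in\mathbb R^n:\ \lambda\ge0,\ \sum_i\lambda_i=1,\ \sum_i\lambda_iz_i=0\Big\}.$$

Then $Q\cap W=A^\top\Lambda$, and *the polytope $\Lambda$ depends only on the $z_i$*. Let $\Lambda_I$ be the set of points of $\Lambda$ supported in $I$, so that $F_I\cap W=A^\top\Lambda_I$.

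Two general position properties hold almost surely.

- Any $d+1$ of the $a_i$ are affinely independent. So the facets of $Q$ are simplices $F_I$, and each point of $\partial Q$ is a convex combination of the $a_i$ in only one way.
- Any $d-1$ of the $z_i$ are affinely independent. So two facets share at most one point of $W$, and each nonempty $\Lambda_I$ is a point or a segment.

Let $s_I$ be the Euclidean length of $\Lambda_I$. Every edge of $Q\cap W$ lies in $\partial Q$, hence in a facet. Thus the edges correspond bijectively to the active sets with $s_I>0$. We study

$$S=\sum_{I\text{ active}}s_I,$$

the total length of the edges in barycentric coordinates.

### Edges are long on average

Fix $I$ and $0<\varepsilon\le1$. The $d$ points $(z_i)_{i\in I}$ have an affine dependence $v\in\mathbb R^I$, unique up to sign, with

$$\sum_{i\in I}v_i=0,\qquad\sum_{i\in I}v_iz_i=0,\qquad\|v\|_1=1.$$

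Put $p=\sum_{i\in I}|v_i|a_i\in F_I$. Let $\Phi_I$ be the map on matrices that dilates $F_I$ about $p$ and leaves the other rows unchanged:

$$a_i\longmapsto a_i'=a_i+\varepsilon(a_i-p)\qquad(i\in I).$$

**Lemma 4.** *Let $f$ be the density of $A$, and let $J=(1+\varepsilon)^{d(d-1)}$. Suppose that, for each $I$, the inequality*
$$J\,f(\Phi_IA)\ge e^{-5}f(A)\tag{3}$$
*fails with probability at most $1/\binom nd$. Then $\mathbb EN\le1+e^5\sqrt d\,\varepsilon^{-1}\,\mathbb ES$.*

*Proof.* Suppose that $I$ is active for $A$, and take $\lambda\in\Lambda_I$. The dilation preserves the hyperplane of $F_I$, so $I$ still spans a facet afterwards. The two vectors

$$\lambda^\pm=\frac{\lambda+\varepsilon|v|\pm\varepsilon v}{1+\varepsilon}$$

are nonnegative and have coordinate sum $1$. Direct substitution gives

$$\sum_{i\in I}\lambda_i^\pm a_i'=\sum_{i\in I}\lambda_ia_i\pm\varepsilon\sum_{i\in I}v_ia_i\in W.$$

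So for the matrix $\Phi_IA$, the set $I$ is active and
$$s_I\ge\|\lambda^+-\lambda^-\|\ge\varepsilon\|v\|\ge\varepsilon/\sqrt d.$$

Next, fix $j\in I$ and describe the rows in $I$ by $a_j$ and the $d-1$ differences $a_i-a_j$. Both $|v|$ and $p-a_j$ are functions of these differences. By Fubini, replacing the coordinate $a_j$ by $p$ preserves Lebesgue measure. In the new coordinates, $\Phi_I$ fixes $p$ and multiplies each difference by $1+\varepsilon$. So, off a null set, $\Phi_I$ is a bijection that multiplies volume by $J$.

Let $E$ be the event that $I$ is active and (3) holds. Then

$$\Pr\big[I\text{ active},\ s_I\ge\varepsilon/\sqrt d\big]\ \ge\ \int_{\Phi_I(E)}f\ =\ \int_EJ\,f\circ\Phi_I\ \ge\ e^{-5}\Big(\Pr[I\text{ active}]-\tbinom nd^{-1}\Big).$$

Sum over $I$. The left sides add up to at most $\sqrt d\,\varepsilon^{-1}\mathbb ES$, and the right sides add up to $e^{-5}(\mathbb EN-1)$. ∎

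### The total length is small

**Lemma 5.** *Suppose that $\mathbb E\|Au\|_\infty\le\rho$ for all unit vectors $u\in W$. Put $m=\sqrt{2\log2n}$.*

*(a) If the $a_i$ are Gaussian with identity covariance, then $\mathbb ES\le2\pi\sqrt{\rho m}$.*

*(b) If each $a_i$ has variance at least $\tau^2$ on every line, then $\mathbb ES\le2\pi\rho/\tau$.*

*Proof.* Let $u(\theta)$, $0\le\theta\le2\pi$, traverse the unit circle of $W$ at unit speed. Put $y(\theta)=Au(\theta)$, so that $y''=-y$. For a positive integer $k$, define

$$h(x)=\frac1k\log\sum_{\nu\text{ vertex of }\Lambda}e^{k\langle\nu,x\rangle},\qquad\gamma(\theta)=\nabla h(y(\theta)),\qquad H(\theta)=\nabla^2h(y(\theta)).$$

The function $h$ is smooth and convex, its Hessian is bounded, and it depends only on the $z_i$. Its gradient at $x$ is the average of the vertices with weights proportional to $e^{k\langle\nu,x\rangle}$. If $\Lambda$ is empty, take $h=0$. In either case $\|\gamma\|_1\le1$.

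We first claim that
$$S\le\liminf_{k\to\infty}\operatorname{length}(\gamma).$$
Indeed, each vertex of $Q\cap W$ is the unique maximizer of some objective $u(\theta_j)$, and the angles $\theta_j$ occur in the same cyclic order as the vertices. The vertex lies in $\partial Q$, so it has a unique preimage $\lambda^j\in\Lambda$. This preimage is the unique maximizer of $\langle\cdot,y(\theta_j)\rangle$ on $\Lambda$, so $\gamma(\theta_j)\to\lambda^j$ as $k\to\infty$. The segments counted in $S$ join consecutive points $\lambda^j$, which proves the claim.

By Fatou's lemma, it now suffices to bound $\mathbb E\operatorname{length}(\gamma)$ for fixed $k$. Since $H$ is positive semidefinite,
$$\|\gamma'\|^2=\|Hy'\|^2\le(\operatorname{tr}H)\,\langle Hy',y'\rangle.$$
Cauchy–Schwarz gives $\mathbb E\operatorname{length}(\gamma)\le\sqrt{TP}$, where

$$T=\mathbb E\int_0^{2\pi}\operatorname{tr}H\,d\theta,\qquad P=\mathbb E\int_0^{2\pi}\langle Hy',y'\rangle\,d\theta.$$

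Integrating by parts around the circle and using $y''=-y$, we get

$$P=\mathbb E\int_0^{2\pi}\langle\gamma',y'\rangle\,d\theta=\mathbb E\int_0^{2\pi}\langle\gamma,y\rangle\,d\theta\le\int_0^{2\pi}\mathbb E\|y\|_\infty\,d\theta\le2\pi\rho.$$

It remains to bound $T$. Fix $\theta$.

(a) The vector $g=y-\mathbb Ey$ is standard Gaussian in $\mathbb R^n$. It is independent of the $z_i$, hence of $h$. Gaussian integration by parts gives
$$\mathbb E\operatorname{tr}H=\mathbb E\langle\gamma,g\rangle\le\mathbb E\|g\|_\infty\le m.$$
Thus $T\le2\pi m$.

(b) Condition on $y(\theta)$ and all the $z_i$. This fixes $H$ and confines each $a_i$ to a line parallel to $u'(\theta)$. The coordinates of $y'$ are then independent, each with variance at least $\tau^2$. So the conditional mean of $\langle Hy',y'\rangle$ is at least $\tau^2\operatorname{tr}H$. Thus $T\le P/\tau^2$. ∎

## 3. The shadow bounds

All that remains is to choose an $\varepsilon$ for which (3) holds.

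**Proof of Theorem 1.** Rescale so that $a_i=\bar a_i+g_i$, where $g_i$ is standard Gaussian and $\|\bar a_i\|\le B:=1/\sigma$. This does not change $N$. Put

$$t=2\sqrt{d\log n},\qquad D=B+2t,\qquad\varepsilon=\frac1{tD\sqrt d}.$$

Since $t\ge2\sqrt d$, we have $\varepsilon\le1/(8d)$ and $2dt+t^2\le1/\varepsilon$.

Fix $I$, and let all sums run over $i\in I$. By concentration, each of the $d+3$ inequalities

$$\|g_i\|\le2t\ \ (i\in I),\qquad\sum\|g_i\|^2\le(d+t)^2,\qquad\sum\langle g_i,\bar a_i\rangle\le tB\sqrt d,\qquad\Big\|\sum g_i\Big\|\le2t\sqrt d$$

fails with probability at most $e^{-t^2/2}=n^{-2d}$. So all of them hold, except with probability at most $n^{-d}\le1/\binom nd$. When they hold, $p$ and the $a_i$ with $i\in I$ have norm at most $D$, and

$$\begin{aligned}
\log\frac{f(A)}{f(\Phi_IA)}&=\varepsilon\sum\langle g_i,\ g_i+\bar a_i-p\rangle+\frac{\varepsilon^2}2\sum\|a_i-p\|^2\\
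&\le\varepsilon(d+t)^2+3\varepsilon tD\sqrt d+2\varepsilon^2dD^2\\
&\le(\varepsilon d^2+1)+3+\tfrac16.
\end{aligned}$$

Also $\log J\ge d(d-1)(\varepsilon-\varepsilon^2)\ge\varepsilon d^2-\frac14$. Hence (3) holds. Lemma 4 and Lemma 5(a), with $\rho=B+m$, give

$$\mathbb EN\le1+2\pi e^5\,d\,t\,(B+2t)\sqrt{m(B+m)}.$$

This is the stated bound. ∎

**Proof of Theorem 2.** Put $\varepsilon=1/(dL(1+R))$. We first check that $\varepsilon\le1$. The open ball of radius $R$ about $\bar a_1$ has $\mu_1$-mass at least $2/3$, so its translate by a distance $2R$ has mass at most $1/3$. Hence $e^{2LR}\ge2$, which gives $LR>1/3$ and $\varepsilon\le1$.

Fix $I$. Except with probability at most $1/\binom nd$, we have $\|a_i\|\le1+R$ for all $i\in I$. In that case $\Phi_I$ moves each of these $d$ rows by at most $2\varepsilon(1+R)=2/(dL)$. So $f(\Phi_IA)\ge e^{-2}f(A)$, and (3) holds.

For every unit vector $u$, a union bound gives
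$$\mathbb E\|Au\|_\infty\le1+r+\sum_{i=1}^n\int_r^\infty\Pr[|\langle a_i-\bar a_i,u\rangle|\ge s]\,ds\le1+2r=:\rho.$$
Lemma 4 and Lemma 5(b) now give

$$\mathbb EN\le1+2\pi e^5\,d^{3/2}L(1+R)(1+2r)/\tau.$$

Finally, the second term absorbs the first. To see this, apply the length estimate of Lemma 5(b) with the fixed segment $[e_1,e_2]$ in place of $\Lambda$. The closed curve $\gamma$ approaches both endpoints, so $2\pi\rho/\tau\ge2\sqrt2$. Since $\varepsilon\le1$, the second term exceeds $1$. ∎

## 4. The algorithm: proof of Theorem 3

We use the shadow vertex rule [GS, B]. It starts at a vertex of $\{x:Ax\le\mathbf 1\}$ that maximizes a given objective, and moves the objective along a line in $W$ that avoids $0$. It pivots through the successive maximizing vertices, visiting none twice. Each edge it crosses maximizes the current objective. It stops at the final objective, or at an unbounded edge along which all later objectives increase. In our applications the constraints have a joint density given $W$, so ties have probability zero.

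Let $x$ be a visited vertex with tight set $I$. The hyperplane $\langle x,\cdot\rangle=1$ supports $Q$ in $F_I$. Moreover, $\operatorname{cone}(a_i:i\in I)$ contains a nonzero objective from $W$, so $F_I$ meets $W$. Thus $I$ is active, and **the rule visits at most $N$ vertices**.

The two phases below follow Vershynin [V].

### Phase I: solve $\max\{c^\top x:Ax\le\mathbf 1\}$

For this phase only, rescale $x$ so that the rows of $A$ have identity covariance and means of norm at most $1/\sigma$. Put

$$\alpha_0=4/\sigma+48d\sqrt{\log n},\qquad\alpha=\max\big(\alpha_0,\ 4\max_i\|a_i\|\big).$$

Repeat the following round until it succeeds.

1. Sample a uniformly random orthogonal matrix $U$ and an independent standard Gaussian matrix $Z$, both $d\times d$. The round fails if some row or column of $Z$ has $\ell_1$-norm above $4d$.
2. Put $M=\mathrm{Id}+Z/(12d)$ and $G=\big(12d\,M+\alpha d^{-1/2}\mathbf 1\mathbf 1^\top\big)U$.
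3. Run the shadow vertex rule on $\{x:Ax\le\mathbf 1,\ Gx\le\mathbf 1\}$. Start at $x_0=G^{-1}\mathbf 1$ and move the objective from $c_0=U^\top\mathbf 1$ to $c$.
4. The round succeeds if it finds an improving ray, or an optimum at which no row of $G$ is tight.

A successful round solves the Phase I problem.

**The start is valid.** By step 1 and the Neumann series, the vectors $w=M^{-1}\mathbf 1$ and $\tilde w=(M^\top)^{-1}\mathbf 1$ lie in $[\frac12,\frac32]^d$. We have

$$GU^\top w=\big(12d+\alpha d^{-1/2}\mathbf 1^\top w\big)\mathbf 1,\qquad G^\top\tilde w=\big(12d+\alpha d^{-1/2}\mathbf 1^\top\tilde w\big)c_0.$$

The first identity gives $\|x_0\|\le3/\alpha$, so $Ax_0<\mathbf 1$ and $x_0$ is a vertex. The second writes $c_0$ as a positive combination of the rows of $G$, so $x_0$ maximizes $c_0$.

**Given $A$, a round succeeds with probability at least $1/10$.** Let $x^*\ne0$ be the almost surely unique optimum of the Phase I problem, or an improving ray if there is no optimum. The round succeeds whenever step 1 passes and $Gx^*\le0$.

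The direction of $Ux^*$ is uniform, so we may write $Ux^*$ as a positive multiple of a standard Gaussian vector $\xi$. Then $Gx^*$ is a positive multiple of

$$12d\,M\xi+\alpha\,(d^{-1/2}\mathbf 1^\top\xi)\,\mathbf 1.\tag{4}$$

We use three estimates.

- We have $d^{-1/2}\mathbf 1^\top\xi\le-1$ with probability more than $0.158$.
- We have $\|\xi\|_\infty\le3\sqrt{\log d}$, except with probability at most $2d^{-7/2}<0.043$.
- Step 1 passes, except with probability at most $2d\,(2e^{1/2})^de^{-4d}<0.01$. This follows from Markov's inequality and $\mathbb Ee^{|Z_{ij}|}\le2e^{1/2}$.

With probability at least $1/10$, all three events occur. Each entry of (4) is then at most $12d\cdot\frac43\cdot3\sqrt{\log d}-\alpha\le0$, as required.

**Cost.** Given $A$, the rounds are independent and identically distributed. By Wald's identity, applied conditionally on $A$, the expected total number of pivots is at most $10$ times that of the first round.

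A round visits at most $\binom{n+d}d\le n^{2d}$ vertices. The event $\alpha\ne\alpha_0$ requires $\|a_i-\bar a_i\|>12d\sqrt{\log n}$ for some $i$, which has probability at most $n^{-2d}$ by concentration. So this event contributes at most $1$ to the expectation.

Otherwise $G$ equals the matrix $G_0$ defined with $\alpha_0$ in place of $\alpha$. Condition on $U$ alone. The plane $\operatorname{span}(c_0,c)$ is then fixed. The $n+d\le2n$ rows of $A$ and $G_0$ are independent Gaussians with identity covariance and means of norm at most $\alpha_0+12d$. By Theorem 1, after rescaling, their expected number of active sets is

$$O\Big(d^{3/2}\log^{3/4}n\,\big(\sigma^{-1}+d\sqrt{\log n}\big)^{3/2}\Big)=O\big(d^{3/2}\sigma^{-3/2}\log^{3/4}n+d^3\log^{3/2}n\big).\tag{5}$$

This bounds the expected cost of Phase I.

### Phase II: move the right-hand side from $\mathbf 1$ to $b$

If Phase I finds an improving ray, we are done. Otherwise it gives an optimal vertex $x^*$ with tight set $I$, and $c=\sum_{i\in I}\beta_ia_i$ with $\beta\ge0$. Consider

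$$K=\{(x,s)\in\mathbb R^{d+1}:\ Ax+s(\mathbf 1-b)\le\mathbf 1\}.$$

Its slice at $s=0$ is the Phase I region, and its slice at $s=1$ is the feasible region of the smoothed LP. The point $(x^*,0)$ lies on the edge of $K$ with tight set $I$. This edge maximizes $(c,\eta_0)$, where $\eta_0=\sum_{i\in I}\beta_i(1-b_i)$.

Follow this edge in the direction of increasing $s$. Continue by the shadow vertex rule with objectives $(c,\eta)$, as $\eta$ increases from $\eta_0$ to $\infty$. Every point of the path maximizes some $(c,\eta)$ on $K$, so it maximizes $c^\top x$ within its own slice. Along the path, $s$ increases to its supremum on $K$. Hence either the path reaches $s=1$ at an optimum of the smoothed LP, or that LP is infeasible.

The plane $\operatorname{span}((c,0),e_{d+1})$ is fixed. The rows $(a_i,1-b_i)$ are independent Gaussians with covariance $\sigma^2\mathrm{Id}$ and means of norm at most $2$. If $n=d$, then $K$ has no vertices and no pivots are needed. Otherwise Theorem 1, in dimension $d+1$ with noise $\sigma/2$, bounds the expected number of pivots by (5) again. ∎
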